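# The Galois refinement of Alperin's weight conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Navarro's Galois refinement of the blockwise Alperin weight conjecture for every finite group and every prime. The Galois automorphism may be combined with an arbitrary automorphism of the group. We deduce the Alperin–McKay–Navarro conjecture for all blocks with abelian defect groups. The proof counts branched covers of a $p$-adic annulus whose ends are glued by a semilinear map.

## 1. Introduction

Fix a prime $p$ and a finite group $G$. Characters take values in $\overline{\mathbb Q}_p$. A *weight* of $G$ is a pair $(Q,\phi)$, where $Q$ is a $p$-subgroup and $\phi\in\operatorname{Irr}(N_G(Q)/Q)$ has defect zero. It belongs to a block $B$ if the block of $N_G(Q)$ containing $\phi$ induces to $B$. Let $\operatorname{Alp}(G)$ and $\operatorname{Alp}(B)$ be the corresponding sets of conjugacy classes of weights. Alperin [Al] conjectured that $|\operatorname{IBr}(B)|=|\operatorname{Alp}(B)|$.

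Let $\mathcal H$ be the group of automorphisms $\zeta\mapsto\zeta^\kappa$ of the $|G|$-th cyclotomic field for which $\kappa$ is congruent to a power of $p$ modulo $|G|_{p'}$. This is the image of $\operatorname{Gal}(\overline{\mathbb Q}_p/\mathbb Q_p)$. Navarro [N2] conjectured that both Alperin's conjecture and the Alperin–McKay conjecture are compatible with $\mathcal H$.

We call an element $\alpha=(a,\kappa)$ of $\operatorname{Aut}(G)\times\mathcal H$ a *twist*. It acts on elements by $\alpha(g)=a(g)^\kappa$, on subgroups through $a$, and on characters by $\chi\mapsto\chi\circ\alpha^{-1}$. Twists permute irreducible Brauer characters, blocks and weights, and they commute with block induction.

**Theorem A.** *Let $B$ be a $p$-block of a finite group $G$, and let $\alpha$ be a twist fixing $B$. Then*
$$|\operatorname{IBr}(B)^\alpha|=|\operatorname{Alp}(B)^\alpha|.$$

A finite set with an action of a cyclic group is determined by its numbers of fixed points, and $\mathcal H$ acts on $\operatorname{IBr}(G)$ and $\operatorname{Alp}(G)$ through a cyclic quotient. So **there is a block-preserving $\mathcal H$-equivariant bijection $\operatorname{IBr}(G)\to\operatorname{Alp}(G)$**.

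**Theorem B.** *Let $B$ have an abelian defect group $D$ and Brauer correspondent $b$ in $N_G(D)$. If a twist $\alpha$ fixes $B$ and $D$, then*
$$|\operatorname{Irr}(B)^\alpha|=|\operatorname{Irr}(b)^\alpha|.$$

All these characters have height zero, by Kessar and Malle [KM]. Thus **the Alperin–McKay–Navarro conjecture [N2, Conjecture B] holds for all blocks with abelian defect groups**. Summing over the blocks of maximal defect gives the McKay–Navarro conjecture for all groups with abelian Sylow $p$-subgroups.

Both theorems come from a Galois version of the Knörr–Robinson identity [KR]. Let $\mathcal C$ be the set of chains $\mathbf c=(1=P_0<P_1<\dots<P_n)$ of $p$-subgroups of $G$. Put $|\mathbf c|=n$, and let $G_{\mathbf c}$ be the stabilizer of $\mathbf c$.

**Theorem C.** *Let $B$ be a block of positive defect fixed by a twist $\alpha$. Then $\sum(-1)^{|\mathbf c|}=0$, where the sum runs over the $\alpha$-fixed $G$-classes of pairs $(\mathbf c,\chi)$ such that $\chi\in\operatorname{Irr}(G_{\mathbf c})$ lies in a block inducing to $B$. The same holds with $\operatorname{IBr}$ in place of $\operatorname{Irr}$.*

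### Previous results

For a long time the counting conjectures were verified family by family. An example is Sambale's treatment [Sa] of the defect groups $D_{2^n}\times C_{2^m}$. A preprint of OpenAI [OA] from September 2026 gives a proof of the numerical blockwise weight conjecture, which is the case $\alpha=1$ of Theorem A. Its conclusion is not equivariant.

The Galois weight conjecture was known for $p$-solvable groups (Turull [T2]) and for special families such as the symmetric and alternating groups and their double covers (see [DHZ]). Feng, Fu and Zhou [FFZ1, FFZ2] reduced it to conditions on simple groups and settled the block-free version for groups with abelian Sylow $2$-subgroups. Their conditions have been checked for some families of simple groups [FFZ1, Zh].

The Alperin–McKay–Navarro conjecture was known, among other cases, for cyclic defect groups [N2], for $p$-solvable groups [T1] and for alternating groups [BN]. It was recently reduced to simple groups [Ch].

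Theorems A–C are new for general $\alpha$. Their proofs use neither the classification of finite simple groups nor the results of [OA]. We treat one twist at a time, so we do not obtain a single bijection equivariant under all of $\operatorname{Aut}(G)\times\mathcal H$, as proposed in [FFZ1]. Nor do we keep track of heights when the defect group is nonabelian.

### Method

We take the overall strategy from [OA]. An alternating sum over chains is written as a $p$-adic limit of counts of covers of a genus one curve with $p$-singular branching. Divisibility of these counts then comes from independent branch points and a translation of $p$-power order.

Galois-fixed characters lead to a relation of the form $yx^\kappa y^{-1}=xu_1\cdots u_m$, which is not a surface relation. We realize it by replacing the elliptic curve with the quotient of $\mathbb G_m$ by a Frobenius-semilinear contraction. This quotient is not an algebraic curve, and two new ingredients are needed.

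1. Moving a branch point does not change a cover beyond a bounded distance, however many branch points lie in between (§4). This lets us count the covers (§6).
2. A local criterion, proved with $p$-adic differential equations, produces a normal $p$-subgroup of the monodromy group (§5). This gives the divisibility (§7).

## 2. Reduction to a congruence

We use the block theory of [N1]. For a central element $z=\sum z(g)g$ and $H\le G$, put $z|_H=\sum_{h\in H}z(h)h$. Let $\lambda_B$ be the modular central character of $B$. Then $b^G=B$ means that $\lambda_b(z|_H)=\lambda_B(z)$ for all $z$.

Block induction is transitive, and it is defined from normalizers of $p$-subgroups and from centralizers of $p$-elements. It is therefore defined from $G_{\mathbf c}$, which is obtained by successively taking the normalizers of $P_n,\dots,P_1$. We write $B_H$ for the union of the blocks of $H$ that induce to $B$.

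Let $\alpha=(a,\kappa)$. The symbol $\sum'_{\mathbf c}$ denotes a sum over representatives of the $a$-stable $G$-orbits on $\mathcal C$. For each representative choose $a_{\mathbf c}\in\operatorname{Inn}(G)a$ fixing $\mathbf c$. Then $\alpha_{\mathbf c}=(a_{\mathbf c},\kappa)$ is a twist of $G_{\mathbf c}$. Put
$$\operatorname{Tr}_m(G,\alpha,z)=\sum_{\chi\in\operatorname{Irr}(G)^\alpha}\omega_\chi(z)^m,$$
where $\omega_\chi$ is the central character of $\chi$.

**Proposition 2.1.** *Let $q$ be a power of $p$. There is an integer $\kappa$ prime to $|G|$, with $\kappa\equiv q\pmod{|G|_{p'}}$, that has the following property. Let $\alpha=(a,\kappa)$, and let $z\in Z(\overline{\mathbb Z}_pG)$ be $\alpha$-invariant and supported on elements of order divisible by $p$. Then*
$$\sum\nolimits'_{\mathbf c}(-1)^{|\mathbf c|}\operatorname{Tr}_m(G_{\mathbf c},\alpha_{\mathbf c},z|_{G_{\mathbf c}})\longrightarrow0$$
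*$p$-adically as $m\to\infty$ through powers of $p$.*

This is proved in §§3–7. We first deduce the theorems, using two standard devices.

*Cancellation of chains* [KR]. Let $Q\ne1$ be a $p$-subgroup of $G_{\mathbf c}$, and let $i$ be maximal with $Q\not\le P_i$. If $P_iQ=P_{i+1}$, delete this term from $\mathbf c$. Otherwise insert $P_iQ$ after $P_i$. This defines an involution $\iota_Q$ on the $Q$-stable chains. It changes the parity of the length, and the construction commutes with automorphisms of $G$. In particular it preserves $G_{\mathbf c}\cap N_G(Q)$.

*Sections.* Consider pairs $(u,\varphi)$, where $u$ is a $p$-element and $\varphi\in\operatorname{IBr}(B_{C_G(u)})$. Such a pair defines a class function $us\mapsto\varphi(s)$ supported on the $p$-section of $u$. By Brauer's second main theorem, these functions form a basis of the span of $\operatorname{Irr}(B)$ as the pairs run over their $G$-classes. Computing the trace of $\alpha$ in both bases gives
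$$|\operatorname{Irr}(B)^\alpha|=\#\{\alpha\text{-fixed }G\text{-classes of pairs }(u,\varphi)\}.\tag{2.1}$$

**Proof of Theorem C.** Apply (2.1) to each $G_{\mathbf c}$. The ordinary sum becomes a signed count of $\alpha$-fixed classes of triples $(\mathbf c,u,\varphi)$, with $u\in G_{\mathbf c}$ a $p$-element and $\varphi\in\operatorname{IBr}(B_{G_{\mathbf c}\cap C_G(u)})$. The involutions $\iota_{\langle u\rangle}$ cancel all terms with $u\ne1$. So the ordinary and modular sums are equal. The modular sum depends only on $\kappa$ modulo $|G|_{p'}$, so we may assume that $\kappa$ is as in Proposition 2.1.

Let $e_B$ be the block idempotent and put
$$z=-e_B\sum_{u\text{ of order }p}u.$$
The linear extension of $\alpha$ permutes the primitive idempotents of $Z(\overline{\mathbb Q}_pG)$, so it is an automorphism of that algebra. Hence $z$ is $\alpha$-invariant. By block orthogonality, $z$ vanishes on $p$-regular elements.

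Let $D\ne1$ be a defect group of $B$. The solutions of $u^p=1$ in $C_G(D)$ form a union of cosets of $\Omega_1(Z(D))$, so their sum annihilates every simple $\overline{\mathbb F}_pN_G(D)$-module. The Brauer homomorphism now gives $\lambda_B(\sum_{u^p=1}u)=0$. Therefore $\lambda_B(z)=1$, while $\lambda_{B'}(z)=0$ for $B'\ne B$.

Consequently, for $\chi\in\operatorname{Irr}(G_{\mathbf c})$, the powers $\omega_\chi(z|_{G_{\mathbf c}})^m$ tend to $1$ if the block of $\chi$ induces to $B$, and to $0$ otherwise. The ordinary sum is thus the limit in Proposition 2.1. ∎

**Proof of Theorem A.** We use induction on $|G|$. If $B$ has defect zero, both sides equal $1$. So assume that $B$ has positive defect.

Suppose $O_p(G)\neq1$. This subgroup acts trivially on simple modules and lies in $Q$ for every weight $(Q,\phi)$. Restriction of coefficients to $N_G(Q)$ commutes with passage to $G/O_p(G)$. So $\operatorname{IBr}(B)$ and $\operatorname{Alp}(B)$ are the corresponding sets for the union of the blocks of $G/O_p(G)$ dominated by $B$, and induction applies.

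Suppose $O_p(G)=1$. Count, with sign $(-1)^{|\mathbf c|}$, the $\alpha$-fixed classes of triples $(\mathbf c,Q,\phi)$ in which $(Q,\phi)$ is a weight of $B_{G_{\mathbf c}}$. There are no terms with $Q=1$, because $B$ has positive defect and $P_1\trianglelefteq G_{\mathbf c}$ when $|\mathbf c|>0$. The other terms cancel under the involutions $\iota_Q$. Together with Theorem C this gives
$$\sum\nolimits'_{\mathbf c}(-1)^{|\mathbf c|}\Big(|\operatorname{IBr}(B_{G_{\mathbf c}})^{\alpha_{\mathbf c}}|-|\operatorname{Alp}(B_{G_{\mathbf c}})^{\alpha_{\mathbf c}}|\Big)=0.$$
If $|\mathbf c|>0$, then $G_{\mathbf c}<G$ and the term vanishes by induction. The remaining term gives the theorem. ∎

**Proof of Theorem B.** If the class of a $p$-element $u$ is $\alpha$-stable, we can change $a$ by an inner automorphism so that $\alpha(u)=u$. Then $\alpha$ restricts to a twist of $C_G(u)$. By (2.1) and Theorem A, $|\operatorname{Irr}(B)^\alpha|$ is therefore the number of $\alpha$-fixed classes of triples $(u,Q,\phi)$ in which $(Q,\phi)$ is a weight of $B_{C_G(u)}$.

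In such a triple $u\in Q$, so $QC_G(Q)$ is normal in $N_{C_G(u)}(Q)$. Hence $\phi$ lies over a block of $QC_G(Q)$ that has defect group $Q$ and induces to $B$. By [N1, Theorem 9.24], some defect group $D'$ of $B$ satisfies $Z(D')\le Q\le D'$. Since $D$ is abelian, $Q$ is conjugate to $D$.

We may therefore count $N_G(D)$-classes of triples with $Q=D$. By Brauer's first main theorem, these are exactly the triples attached in the same way to the block $b$ of $N_G(D)$. ∎

## 3. Covers of $p$-adic curves

From now on $d=|G|$. All constants are chosen to work for every group of order at most $d$.

Let $C$ be a complete algebraically closed extension of $\mathbb Q_p$, with $v(p)=1$ and $|\cdot|=p^{-v(\cdot)}$. Analytic spaces are Berkovich spaces. For rational $r<s$, let $A[r,s]$ be the annulus $r\le v(x)\le s$, and let $A(r,s)$ be the open annulus.

A *$G$-cover* of a smooth curve, *branched in* a discrete set $S$, is a finite normal cover with a right $G$-action that is a $G$-torsor outside $S$. It need not be connected, and it may be unramified at points of $S$. Over a connected base, an automorphism is determined by its effect on one unramified point. In particular the automorphism group has order dividing $d$.

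Fix compatible primitive roots of unity $\zeta_e\in C$. The *local monodromy* $c_t(Y)$ at $t$ is the conjugacy class of the element that fixes a point over $t$ and acts on its tangent line by $\zeta_e$, where $e$ is the ramification index.

For $g\in G$ of order $e$, the *Kummer cover* $K_g$ is induced from $w^e=x$ through $\zeta_e\mapsto g$. On any annulus, $K_g\cong K_h$ if and only if $g$ and $h$ are conjugate, and $\operatorname{Aut}K_g\cong C_G(g)$.

### Results that we use

**(F1) Patching and Riemann's existence theorem.** Covers can be glued along annuli, and covers of projective curves are algebraic. Such a cover descends uniquely to any algebraically closed subfield over which the curve and the branch points are defined. The $G$-covers of $\mathbb P^1$ branched in $\{t_1,\dots,t_k\}$ form a groupoid equivalent to that of tuples $(u_i)\in G^k$ with product $1$, under conjugation. Here $u_i$ lies in the local monodromy class at $t_i$.

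Fix disjoint finite sets $\Sigma$ and $\Xi\ne\emptyset$ in $\mathbb P^1(C)$. Covers branched in $\Sigma\cup\{t\}$, with a chosen point over each element of $\Xi$, have a fine moduli space. This Hurwitz space is finite étale over the $t$-line $\mathbb P^1\setminus(\Sigma\cup\Xi)$, and the local monodromy classes are locally constant on it. See [RW].

**(F2) Spreading out.** Extension of $C$ preserves connectedness, so it is fully faithful on finite étale covers. Let $V$ be affinoid and let $\bar\xi$ be a geometric point of a curve $X$. Given a finite étale cover of $V\times X$, a section over $V\times\bar\xi$ extends over $V\times W$ for some étale neighbourhood $W$ of $\bar\xi$. (Approximate the corresponding idempotent and apply Newton's method.) Likewise, an isomorphism of finite étale covers of $X$ at a point extends to a neighbourhood [Be, §3.4].

**(F3) Local structure of curves** [Be, §3.6]. Every point of a smooth curve without boundary has a connected affinoid neighbourhood $V$ inside an open set $V^+$ with the following properties. The complement $V^+\setminus V$ is a finite disjoint union of open annuli, and gluing a disc along each of them gives a smooth projective curve.

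**(F4) Covers of annuli** (Lütkebohmert [Lü]; also Ramero [Ra]). There is an integer $R_0=R_0(p,d)\geq1$ such that every $G$-torsor on $A[r-R_0,s+R_0]$ is a Kummer cover on $A[r,s]$.

It follows that a torsor on the disc $v(x)\ge r$ is trivial on $v(x)\ge r+R_0$. Indeed, its restriction to the smaller disc extends to a cover of $\mathbb P^1$ branched only at $\infty$.

**(F5) Radii of convergence.** The *Gauss field* in $b_1,\dots,b_n$ over $C$ is the completion of $C(b_1,\dots,b_n)$ for the Gauss norm. Let $L$ be a finite unramified extension of it, and let $\partial=\partial/\partial b_1$. Extend $\partial$ to functions on annuli over $L$ by $\partial x=0$. Let $E_r$ be the completion of $L(x)$ for the Gauss valuation with $v(x)=r$. On $L$, on $E_r$, and on finite unramified extensions of $E_r$, the operators $\partial^k/k!$ have norm at most $1$ [KX, Lemma 1.4.5].

The *radius* of a $\partial$-module over $E_r$ is the largest $\rho\le1$ such that the Taylor series
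$$\sum_{k\ge0}\frac{\partial^k(g)}{k!}h^k$$
of all its elements $g$ converge for $|h|<\rho$. Let $M$ be a vector bundle of rank at most $d$ on an annulus over $L$, with an action of $\partial$ satisfying the Leibniz rule. List the radii of the composition factors of $M_r=M\otimes E_r$, each repeated according to its dimension, as $p^{-f_1(r)}\le p^{-f_2(r)}\le\cdots$. Kedlaya and Xiao prove the following [KX, Theorems 2.2.6 and 2.3.5]; see also [Xi, §1].

* **(a)** Each sum $f_1+\dots+f_i$ is continuous and convex. Where $f_i>0$, it is piecewise affine with slopes in $\frac1{d!}\mathbb Z$.
* **(b)** Suppose that $f_1+\dots+f_i$ is affine and $f_i>f_{i+1}$ on an open interval. Then over the corresponding open annulus $M=M'\oplus M''$ as a $\partial$-module, where $M'$ accounts for the first $i$ radii and $M''$ for the others.

We apply this to the functions on a cover. A derivation preserving the ideal of the reduced branch locus lifts to a normal cover in characteristic zero, as one checks at primes of height one. So if the branch points are annihilated by $\partial$, the functions on the cover form such a module $M$.

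In this situation $M_r$ is a $G$-torsor over $E_r$. Pull it back to the generic open unit disc by the Taylor map. By (F4), it splits geometrically on $v(h)>R_0$. By the interpretation of the radius on the generic disc [KX, §1.2], we get
$$0\le f_i(r)\le R_0.\tag{3.1}$$

### Two lemmas

**Lemma 3.1.** *Let $V$ be a connected affinoid, $X$ a connected curve, and $\mathcal P$ a $G$-torsor on $V\times X$. Suppose that its restriction to each geometric fibre $V\times\bar\xi$ is the base change of a torsor on $V$, and that one of these restrictions is trivial. Then $\mathcal P$ is pulled back from $X$.*

*Proof.* By (F2), the torsor on $V$ attached to $\bar\xi$ is unique up to isomorphism. Applying (F2) to the finite étale space of isomorphisms shows that it is locally constant in $\xi$. So it is always trivial, and $\mathcal P$ is trivial on $V\times W$ for the members $W$ of an étale covering of $X$. Since $V$ is geometrically connected, the transition functions come from $X$. ∎

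The next lemma is a variant of a theorem of Garuti [Ga].

**Lemma 3.2.** *Suppose $v(C^\times)=\mathbb Q$. If $Y$ is a $G$-cover of an open annulus containing $A[r,s]$, then $Y|_{A[r,s]}$ extends to a $G$-cover of $\mathbb P^1$.*

*Proof.* Let $\xi$ be a point of the skeleton at which $v(x)$ is irrational. Let $\Gamma$ be the absolute Galois group of $C(x)$, and $\Gamma_\xi$ a decomposition group at $\xi$. The residue field of this valuation is algebraically closed, so $\Gamma_\xi$ is prosolvable. Both groups have cohomological dimension at most $1$, by Tsen's theorem.

For a finite $\Gamma$-module $N$, the map $H^1(\Gamma,N)\to H^1(\Gamma_\xi,N)$ is onto. For a sum of modules induced from $\mu_e$ this follows from Kummer theory and weak approximation. Every $N$ is a quotient of such a sum, and $H^1(\Gamma_\xi,-)$ is right exact.

We claim that every continuous homomorphism $\rho$ from $\Gamma_\xi$ to a finite solvable group $H$ extends to $\Gamma$. Take an abelian normal subgroup $N\ne1$ of $H$. By induction the map to $H/N$ extends to $\Gamma$, and this extension lifts to $H$ because $\Gamma$ is projective. On $\Gamma_\xi$ the lift differs from $\rho$ by a cocycle with values in $N$. That cocycle extends to $\Gamma$, which proves the claim.

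Thus $Y$ agrees at $\xi$ with a cover of $\mathbb P^1$. By (F2) they agree on an annulus around $\xi$. Choose such a point $\xi$ on each side of $[r,s]$ and glue. ∎

## 4. Locality

Put $R=d!\,R_0$. The point of the next result is that $R$ does not depend on the number or position of the branch points.

**Proposition 4.1.** *Let $D=\{v(x)\ge0\}$ and $D'=\{v(x)\ge R\}$. Let $S\subset D(C)$ be finite and $x_0\in D'(C)\setminus S$. Let $T$ be a connected smooth curve without boundary. Let $\mathcal Y\to T\times D$ be a finite normal $G$-cover, étale outside $T\times S$, with a section over $T\times\{x_0\}$. Then the pointed covers of $D'$ given by the points of $T(C)$ are all isomorphic.*

*Proof.* We may assume $x_0=0$. All extension fields below are complete and algebraically closed.

*Step 1. For every $C'\supseteq C$ and every $x\in D'(C')\setminus S$, the torsor $\mathcal Y_x$ on $T_{C'}$ is trivial over every open disc.*

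Let $\Delta\subset T_{C'}$ be a closed disc with coordinate $b$, where $|b|\le1$. Apply (F5) to the functions on $\mathcal Y|_{\Delta\times D}$, with scalars extended to the Gauss field in $b$. The section over $\Delta\times\{0\}$ extends over $\Delta$ times a small disc. Hence $f_1(r)=0$ for large $r$. By convexity, $f_1$ has slope at most $-1/d!$ wherever it is positive. By (3.1), $f_1(R)=0$.

The supremum norm on $\mathcal Y|_{\Delta\times D'}$ is attained over the Gauss point of $\Delta\times D'$. So the Taylor series of every function $g$ on this space converges in the supremum norm for $|h|<1$. For a point $y$ over $(0,x)$, the homomorphism
$$g\longmapsto\sum_k\frac{\partial^k(g)(y)}{k!}\,b^k$$
defines a section of $\mathcal Y_x$ over $|b|<1$. Every open disc is an increasing union of such discs, and Step 1 follows.

*Step 2. For $V\subset V^+\subset T$ as in (F3), the torsor $\mathcal Y_x$ on $V_{C'}$ descends to $C$.*

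In a component of $V^+\setminus V$, choose closed subannuli $A\subset A^+$ with a positive margin on both sides. Work over $C'$, and let $\mathcal P$ be the restriction of $\mathcal Y_x$ to $A^+$. Given $j\geq1$, choose $\rho<1$ such that the group $\Delta=\{|h-1|\le\rho\}$ contains $\mu_{p^j}$.

Pull $\mathcal P$ back along the multiplication $\Delta\times A^+\to A^+$. By Step 1, applied over extensions of $C'$, the result is trivial on every geometric fibre of the projection to $A^+$. By Lemma 3.1 it is isomorphic to the pullback of $\mathcal P$ along that projection. There is a unique such isomorphism that is the identity on $\{1\}\times A^+$. By uniqueness it defines an action of $\Delta$ on $\mathcal P$.

So $\mathcal P$ descends along the $p^j$-th power map of $A^+$. This map multiplies the margins by $p^j$. For large $j$, (F4) shows that the descended torsor is a Kummer cover on the image of $A$. Hence $\mathcal P|_A$ is a Kummer cover.

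Do this in each component of $V^+\setminus V$ and glue in Kummer covers of the discs of (F3). This extends $\mathcal Y_x|_{V_{C'}}$ to a cover of a projective curve defined over $C$, branched only at the centres of the discs. By (F1) the cover descends to $C$.

*Step 3.* By Step 2 and Lemma 3.1, the restriction of $\mathcal Y$ to $V\times(D'\setminus S)$ is pulled back from $D'\setminus S$. The section over $V\times\{0\}$ is constant, since $V$ is connected. So the points of $V(C)$ give isomorphic pointed covers. The interiors of the sets $V$ cover the connected space $T$, and $T(C)$ is dense in $T$. The proposition follows. ∎

We apply this to connected components of the Hurwitz spaces of (F1). Suppose that $t$ varies in a connected open set $\Omega$ disjoint from $D$ and from $\Sigma\cup\Xi$. Each component of the Hurwitz space over $\Omega$ is finite étale of constant degree over $\Omega$. On each component, the pointed cover of $D'$ is constant. By a change of coordinate, the same holds for any closed disc in $\mathbb P^1$ and a subdisc shrunk by $R$.

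**Corollary 4.2.** *Suppose $v(C^\times)=\mathbb Q$, and let $C_0\subseteq C$ be a complete algebraically closed subfield. Let $Y$ be a $G$-cover of an open annulus containing $A[r-R,s+R]$, and suppose that its branch points in $A[r-R,s+R]$ lie in $C_0$. Then $Y|_{A[r,s]}$ is the restriction of a cover of $\mathbb P^1$ defined over $C_0$.*

*Proof.* Extend $Y|_{A[r-R,s+R]}$ to $\mathbb P^1$ by Lemma 3.2. The new branch points lie in the open discs $v>s+R$ and $v<r-R$. Move them one at a time, within these discs, to points of $C_0$. By Proposition 4.1 the cover of $A[r,s]$ does not change. Now apply (F1). ∎

## 5. A criterion for a normal $p$-subgroup

**Proposition 5.1.** *For every $n\ge1$ there is $\delta=\delta(p,d,n)\in(0,1)$ with the following property.*

*Let $C_0$ be complete and algebraically closed with value group $\mathbb Q$. Let $F$ be the Gauss field in $b_1,\dots,b_n$ over $C_0$, and let $t_j=\lambda_jb_j$ with $\lambda_j\in C_0$ and $0\le v(\lambda_j)\le\delta$. Let $L/F$ be a finite extension whose residue extension has inseparable degree less than $p^n$. Let $|J|\le d$, and let $Y$ be a $J$-cover of $A[-1,1]$ over $L$ such that*

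1. *$Y$ is branched only at $t_1,\dots,t_n$ and at points of $C_0$;*
2. *the ramification index at each $t_j$ is divisible by $p$;*
3. *$Y$ is connected over every subannulus $A[r,s]$ with $s-r\ge\delta$.*

*Then $O_p(J)\ne1$.*

*Proof. Step 1: a derivation.* By the bound on the inseparable degree, the residues of the $b_j$ are not all $p$-th powers in the residue field of $L$. Say the residue of $b_1$ is not. Then it is part of a separating transcendence basis over the residue field of $C_0$.

By Krasner's lemma, $L$ is the completion of a finite extension of $C_0(b_1,\dots,b_n)$. Lift the basis to elements $b_1,b_2',\dots,b_n'$ of that extension. Then $L$ is finite over the Gauss field in these elements, with the same value group and a separable residue extension. Gauss fields over $C_0$ are stable [BGR, 5.3.2], so this extension is unramified. Thus (F5) applies, with a derivation $\partial$ that annihilates $C_0$ and satisfies $\partial t_1=\lambda_1$.

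*Step 2: intervals on which the radii are affine.* Put $\gamma=1/(4n)$ and require $\delta<\gamma$. The annuli $A[\gamma,2\gamma]$ and $A[-2\gamma,-\gamma]$ contain none of the $t_j$. On each of them, the functions on $Y$ form a $\partial$-module $M$.

Suppose that $f_1,\dots,f_{i-1}$ are affine on an interval of length $l$. There $f_i$ is convex with values in $[0,R_0]$. Its zero set is an interval, possibly empty, so by (F5a) it is piecewise affine with slopes in $\frac1{d!}\mathbb Z$. On the middle third its slopes have absolute value at most $3R_0/l$, so it has at most $6R/l$ breaks there. Hence $f_i$ is affine on a subinterval whose length is bounded below in terms of $p$, $d$ and $l$.

By induction on $i$, there are open intervals $I_+\subset[\gamma,2\gamma]$ and $I_-\subset[-2\gamma,-\gamma]$ on which all $f_i$ are affine, of length at least some $\delta_1(p,d,n)>0$. We fix $\delta<\min(\gamma,\delta_1)$. On each of these intervals, every $f_i$ is either everywhere positive or identically zero.

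*Step 3: $f_1$ is positive on $I_+$ or on $I_-$.* Suppose not, and choose rational $r_\pm\in I_\pm$. Let $\mathcal A$ be the ring of functions on $Y$ over $A[r_-,r_+]$, and put $\Pi=\prod_j(x-t_j)$. The derivation $\Pi\partial$ preserves $\mathcal A$. So does $\Pi^k\partial^k$, by the identity
$$\Pi^{k+1}\partial^{k+1}=\big(\Pi\partial-k\,\partial(\Pi)\big)\Pi^k\partial^k.$$
At both ends of the annulus we have $|\Pi|\le p^{2n\gamma}=p^{1/2}$ and $f_1=0$. The maximum principle gives, for every $g\in\mathcal A$,
$$\limsup_k\big\|\Pi^k\partial^k(g)/k!\big\|^{1/k}\le p^{1/2}.\tag{5.1}$$

Choose a point $y$ over $t_1$, with ramification index $e$, and a function $g\in\mathcal A$ with a simple zero at $y$. After a finite extension of constants, expand $g=g_1w+\cdots$, where $w^e=x-t_1$ and $g_1\ne0$. The coefficient of $w$ in $\Pi^k\partial^k(g)/k!$ is
$$g_1\binom{1/e}{k}\Big(-\lambda_1\prod_{j>1}(t_1-t_j)\Big)^k.$$
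Since $p\mid e$, the binomial coefficient has absolute value at least $p^k$. Also $v(t_1-t_j)=\min(v(\lambda_1),v(\lambda_j))\le\delta$. So the coefficient has absolute value at least
$$|g_1|\,p^{k(1-n\delta)}\ge|g_1|\,p^{3k/4}.$$
Taking the coefficient of $w$ is a bounded linear map on $\mathcal A$, because it factors through $\mathcal A/\mathfrak m_y^2$. This contradicts (5.1).

*Step 4: the normal subgroup.* Work over one of the intervals $I_\pm$ on which $f_1>0$. Let $i$ be the last index with $f_i>0$. It is less than the rank, since the function $1$ generates a submodule of radius $1$. By (F5b), $M=M'\oplus M''$, where $M'\ne0$ has all radii less than $1$ and $M''$ has all radii equal to $1$.

Choose a closed subannulus $W$ of length at least $\delta$, and a rational $r$ in its range. The elements of $M_r$ whose Taylor series converge for $|h|<1$ form the largest submodule of radius $1$, which is $M''_r$. This description shows that $M''_r$ is a $J$-stable subalgebra of $M_r$.

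Let $\mathcal K$ be the fraction field of $\mathcal O(W)$. By hypothesis 3, $M\otimes\mathcal K$ is a Galois field extension of $\mathcal K$ with group $J$. It contains the proper $J$-stable subfield
$$M''\otimes\mathcal K=(M\otimes\mathcal K)\cap M_r''.$$
This is the fixed field of a normal subgroup $Q\ne1$ of $J$, and $Q$ fixes $M_r''$ pointwise.

The algebra $M_r$ is a product of Galois extensions of $E_r$. The subalgebra $M''_r$ contains all idempotents and, by (F5), the maximal unramified subextension of each factor. So $Q$ lies in the inertia group of a factor. Since the value group of $E_r$ is divisible, this inertia group is a $p$-group. ∎

## 6. Twisted covers

For an algebraically closed field $\mathsf k$ of characteristic $p$, let $C_{\mathsf k}$ be the $p$-adic Mal'cev–Neumann field with residue field $\mathsf k$ and value group $\mathbb Q$ [Po]. Its elements are the series $\sum_{r\in\mathbb Q}[c_r]p^r$ with Teichmüller coefficients and well-ordered support. It is complete and algebraically closed, and it is functorial in $\mathsf k$.

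Put $C=C_{\mathsf k}$, and let $\sigma$ be the isometric automorphism induced by $c\mapsto c^{1/q}$. Define $\kappa$ by $\sigma^{-1}(\zeta_d)=\zeta_d^\kappa$. Then $\kappa\equiv q\pmod{d_{p'}}$. Moreover $\kappa$ does not depend on $\mathsf k$, since $\zeta_d\in C_{\overline{\mathbb F}_p}$. We prove Proposition 2.1 for this $\kappa$. Let $\alpha=(a,\kappa)$.

Let $\theta$ be the $\sigma$-semilinear automorphism of $\mathbb G_m^{\mathrm{an}}$ given on points by
$$\theta(x)=p^{12R}\sigma(x).$$
For a $G$-cover $Y$, let $\theta_*Y$ be its transport along $\theta$, with the group action transported along $a$. If $g$ acts on a tangent line of $Y$ by $\zeta$, then $a(g)$ acts on the corresponding line of $\theta_*Y$ by $\sigma(\zeta)$. Hence
$$c_{\theta(t)}(\theta_*Y)=\alpha(c_t(Y)),\qquad\theta_*K_g\cong K_{\alpha(g)}.\tag{6.1}$$

Let $S\subset C^\times$ be a union of $m$ orbits of $\theta$. A *twisted cover* is a $G$-cover $Y$ of $\mathbb G_m^{\mathrm{an}}$ branched in $S$, together with an isomorphism $\theta_*Y\cong Y$. Equivalently, $Y$ carries a semilinear automorphism $\Phi$ over $\theta$ with $\Phi(yg)=\Phi(y)a(g)$. For an $\alpha$-invariant central element $z$, put
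$$z(Y)=\prod_{t\in S/\theta}z(c_t(Y)).$$
This is well defined by (6.1).

### Cutting and filling

Put
$$U=A[-3R,3R],\quad O=A[2R,10R],\quad V_+=A[2R,3R],\quad V_-=A[-3R,-2R].$$
The $\theta$-translates of $U$ and $O$ cover $\mathbb G_m^{\mathrm{an}}$, and they overlap in the translates of $V_\pm$.

A cover $Z$ of $O$ branched in $S\cap O$ determines covers $Z_+=Z|_{V_+}$ and $Z_-=\theta_*^{-1}(Z|_{\theta V_-})$ of $V_\pm$. A *filling* of $Z$ is a cover $X$ of $U$ branched in $S\cap U$, together with isomorphisms $X|_{V_\pm}\cong Z_\pm$. Fillings have no nontrivial automorphisms. Let $\mathcal F(Z,S)$ be the set of their isomorphism classes.

By gluing, a filling $X$ is the same as a twisted cover $Z\cup X$ whose restriction to $O$ is identified with $Z$. So for any isomorphism invariant $\psi$ of twisted covers,
$$\sum_Y\frac{\psi(Y)}{|\operatorname{Aut}Y|}=\sum_Z\frac1{|\operatorname{Aut}Z|}\sum_{X\in\mathcal F(Z,S)}\psi(Z\cup X).\tag{6.2}$$
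Until finiteness is proved, we take $\psi\ge0$ and allow the value $\infty$.

Suppose that $Z$ has a filling. By Lemma 3.2, the covers $Z_\pm$ extend to covers $\bar Z_\pm$ of the discs
$$D_+=\{v\ge2R\},\qquad D_-=\{v\le-2R\}$$
in $\mathbb P^1$. Let $\Sigma$ be the set of their branch points outside $U$. Choose points $w_\pm$ of $\bar Z_\pm$ over points $x_\pm\in V_\pm(C)\setminus S$. Gluing in $\bar Z_\pm$ gives the following description.

> **(∗)** $\mathcal F(Z,S)$ is the set of isomorphism classes of triples $(X,y_+,y_-)$, where $X$ is a cover of $\mathbb P^1$ branched in $\Sigma\cup(S\cap U)$, the point $y_\pm$ lies over $x_\pm$, and $(X|_{D_\pm},y_\pm)\cong(\bar Z_\pm,w_\pm)$.

**Proposition 6.1.** *For every $S$ as above, there are finitely many twisted covers up to isomorphism, and*
$$\sum_Y\frac{z(Y)}{|\operatorname{Aut}Y|}=\operatorname{Tr}_m(G,\alpha,z).$$

*Proof.* The argument below, applied first to $z=\sum_{g\in G}g$, proves finiteness. It then applies to every $z$.

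Let one point $t\in S\cap A(-R,R)$ vary in $A(-R,R)$, avoiding the other points of $S$, and let its $\theta$-orbit vary with it. The set $S\cap O$ does not change. Fix a cover $Z$ that has a filling for some position of $t$.

Apply Proposition 4.1 to the discs $v\geq R$ and $v\leq -R$. It shows that the conditions in (∗) are constant on each component of the Hurwitz space over the range of $t$. The local monodromy classes are also constant on each component. Hence the inner sum in (6.2), with $\psi=z$, is independent of $t$.

Multiplication by $p^r$, for $r\in\mathbb Q$, commutes with $\theta$. So the same argument applies in every annulus $A(r-R,r+R)$. After finitely many moves we may assume that $S$ has orbit representatives $t_1,\dots,t_m$ of valuation $0$.

By (F4), every twisted cover now restricts on $O$ to a Kummer cover $Z=K_g$. By (6.1), $Z_-\cong K_h$ with $h=\alpha^{-1}(g)$. Take Kummer covers for $\bar Z_\pm$. Again by (F4), every cover of $\mathbb P^1$ branched in $\{0,\infty,t_1,\dots,t_m\}$ is a Kummer cover on $D_+$ and on $D_-$.

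So a filling is such a cover, with local monodromy $g^G$ at $0$ and $(h^{-1})^G$ at $\infty$, together with one of $|C_G(g)||C_G(h)|$ pairs of identifications. By Riemann's existence theorem, the contribution of $Z$ to (6.2) is
$$\frac1{|C_G(g)|}\cdot\frac{|C_G(g)||C_G(h)|}{|G|}\sum_{\substack{g'\in g^G,\ h'\in h^G\\ g'u_1\cdots u_m=h'}}z(u_1)\cdots z(u_m).$$
This is the coefficient of the class sum of $h$ in the product of $z^m$ with the class sum of $g$. Summing over the classes $g^G$ gives the trace of $y\mapsto\alpha(yz^m)$ on $Z(\overline{\mathbb Q}_pG)$. In the basis of primitive idempotents, this trace is $\operatorname{Tr}_m(G,\alpha,z)$. ∎

### The alternating sum

For a twisted cover $Y$, consider the maps $s:\pi_0(Y)\to\mathcal C$ that satisfy
$$s(yg)=g^{-1}s(y)g,\qquad s(\Phi y)=a(s(y)).$$
The image of such a map is an $a$-stable $G$-orbit of chains. Let $|s|$ be their length, and put $\varepsilon(Y)=\sum_s(-1)^{|s|}$.

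Let $\mathbf c$ represent an $a$-stable orbit, and write $a_{\mathbf c}(g)=h^{-1}a(g)h$. If $s$ has this orbit as its image, then $s^{-1}(\mathbf c)$, with the map $y\mapsto\Phi(y)h$, is a twisted cover for $(G_{\mathbf c},a_{\mathbf c})$. This gives an equivalence between such pairs $(Y,s)$ and twisted covers for $(G_{\mathbf c},a_{\mathbf c})$. Its inverse is extension of the structure group. Proposition 6.1 therefore gives
$$\sum\nolimits'_{\mathbf c}(-1)^{|\mathbf c|}\operatorname{Tr}_m(G_{\mathbf c},\alpha_{\mathbf c},z|_{G_{\mathbf c}})=\sum_Y\frac{\varepsilon(Y)z(Y)}{|\operatorname{Aut}Y|}.\tag{6.3}$$

**Lemma 6.2.** *Let $J\le G$ be the stabilizer of a component of $Y$. If $O_p(J)\ne1$, then $\varepsilon(Y)=0$.*

*Proof.* For $y\in\pi_0(Y)$ put $Q_y=O_p(\operatorname{Stab}_G(y))\neq1$. Then $Q_y$ stabilizes $s(y)$, and we have $Q_{yg}=g^{-1}Q_yg$ and $Q_{\Phi y}=a(Q_y)$. So replacing $s$ by $y\mapsto\iota_{Q_y}(s(y))$ is a sign-reversing involution. ∎

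## 7. Proof of Proposition 2.1

Let $z$ be as in the proposition. Fix $n\ge1$, put $N=p^n$, and take $\delta$ from Proposition 5.1. Let $m$ be a power of $p$ so large that $\eta=12R/m$ satisfies
$$(d+1)N\eta\le\delta.$$
In particular $N\mid m$ and $n\eta\le\delta$. We show that (6.3) lies in $\frac Nd\overline{\mathbb Z}_p$. Since $n$ is arbitrary, this proves the proposition.

**Step 1: choice of the branch points.** Let $\mathsf k$ be an algebraic closure of $\mathbb F_p(s_1,\dots,s_m)$, where the $s_i$ are indeterminates. Define $s_i$ for all $i\in\mathbb Z$ by $s_{i+m}=s_i^{1/q}$. Any $m$ consecutive $s_i$ form a transcendence basis. Put
$$t_i=p^{i\eta}[s_i],\qquad S=\{t_i:i\in\mathbb Z\}.$$
Then $\theta(t_i)=t_{i+m}$.

Choose an automorphism of $\mathsf k$ over $\overline{\mathbb F}_p$ with $s_i\mapsto s_{i+1}$ for $1\le i\le m$. It commutes with Frobenius, so it sends $s_i$ to $s_{i+1}$ for all $i$. The induced automorphism of $C$ fixes all roots of unity and commutes with $\sigma$. Composing it with multiplication by $p^\eta$ gives a semilinear automorphism $\tau$ of $\mathbb G_m^{\mathrm{an}}$ that commutes with $\theta$ and satisfies $\tau(t_i)=t_{i+1}$.

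Transport along $\tau$, with the $G$-action unchanged, permutes the twisted covers. It preserves $\varepsilon(Y)$, $z(Y)$ and $|\operatorname{Aut}Y|$.

**Step 2: types.** For $i\in\mathbb Z$ and $1\le j\le d+1$, put $W_{i,j}=A[i\eta,(i+jN)\eta]$. The *type* of a twisted cover $Y$ is the function
$$\nu(i,j)=|\pi_0(Y|_{W_{i,j}})|.$$
It depends only on $i$ modulo $m$, and $\tau$ shifts $i$ by one.

The covers of a given type contribute an element of $\frac1d\overline{\mathbb Z}_p$ to (6.3), and shifted types contribute equally. Call a type *periodic* if it is invariant under $i\mapsto i+N$. The orbit of a nonperiodic type under the $p$-group $\mathbb Z/m$ has length divisible by $N$. So the nonperiodic types together contribute an element of $\frac Nd\overline{\mathbb Z}_p$.

**Step 3: periodic types.** We claim that if $Y$ has periodic type, then
$$\pi_0(Y|_{A[r,s]})\to\pi_0(Y)\ \text{ is bijective whenever }s-r\ge\delta.\tag{7.1}$$

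Every inclusion of annuli induces a surjection on $\pi_0$ of the cover. The numbers $\nu(iN,j)$ are independent of $i$, nonincreasing in $j$, and lie between $1$ and $d$. So $\nu(iN,j)=\nu(iN,j+1)$ for some $j\le d$. For this $j$ and all $i$, both inclusions
$$W_{iN,j}\subset W_{iN,j+1}\supset W_{(i+1)N,j}$$
induce bijections on $\pi_0$.

The annuli $W_{iN,j+1}$ cover $\mathbb G_m^{\mathrm{an}}$, and consecutive ones intersect in the annuli $W_{iN,j}$. Adjoining them one at a time shows that $\pi_0(Y|_{W_{iN,j}})\to\pi_0(Y)$ is bijective. Every annulus of length at least $\delta$ contains some $W_{iN,j}$, which proves (7.1).

By (6.2), it remains to prove the following for each $Z$ that has a filling:
$$\sum_{\substack{X\in\mathcal F(Z,S)\\ Z\cup X\text{ of periodic type}}}\varepsilon(Z\cup X)\,z(Z\cup X)\ \in\ N\,\overline{\mathbb Z}_p.\tag{7.2}$$

**Step 4: a Galois action on the fillings.** Let $\mathsf k_0\subset\mathsf k$ be the algebraic closure of the field generated by the $s_i$ with $|i\eta|\le5R$ and $i\notin\{1,\dots,n\}$. Put $C_0=C_{\mathsf k_0}$. Since $10R<m\eta$, the elements $s_1,\dots,s_n$ are algebraically independent over $\mathsf k_0$. So the closure $F$ of $C_0([s_1],\dots,[s_n])$ in $C$ is a Gauss field.

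The points $t_1,\dots,t_n$ have valuations in $[0,\delta]$, and all other points of $S\cap A[-5R,5R]$ lie in $C_0$. By Corollary 4.2, we can choose $\bar Z_\pm$, $\Sigma$, $x_\pm$ and $w_\pm$ in (∗) to be defined over $C_0$.

All branch points in (∗) are now $F$-rational. So the triples $(X,y_+,y_-)$ are defined over the algebraic closure $\bar F\subset C$. The elements of $\operatorname{Gal}(\bar F/F)$ are isometries fixing $C_0$, and they extend to the completion of $\bar F$. By (F2), the conditions in (∗) can be tested over this completion. Hence $\operatorname{Gal}(\bar F/F)$ acts on the finite set $\mathcal F(Z,S)$. This action preserves:

* the local monodromy classes, since it fixes the branch points and the roots of unity;
* the number of components of $X$ over each subannulus $A[r,s]$ of $U$;
* the $G$-set $\pi_0(X|_U)$, together with the maps to it from $\pi_0(Z_\pm)$, up to isomorphism.

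The first item shows that $z(Z\cup X)$ is constant on orbits. Each $W_{i,j}$ has length less than $R$, so it lies in a translate of $U$ or of $O$. By the second item, the type is therefore constant on orbits. The third item, together with $Z$, determines $\pi_0(Z\cup X)$ with its actions of $G$ and $\Phi$. So $\varepsilon(Z\cup X)$ is constant on orbits too.

**Step 5: the inertia orbits are long.** The inertia subgroup $I$ of $\operatorname{Gal}(\bar F/F)$ is a pro-$p$ group, because the value group of $F$ is divisible. To prove (7.2), it suffices to show that every $X$ giving a nonzero term has an $I$-orbit of length at least $N$.

Suppose that the orbit is shorter, and put $Y=Z\cup X$. The triple $(X,y_+,y_-)$ has no nontrivial automorphisms, so it descends to the fixed field $L$ of its stabilizer in $\operatorname{Gal}(\bar F/F)$. The length of its $I$-orbit is $[LF^{\mathrm{ur}}:F^{\mathrm{ur}}]$. Hence the residue extension of $L/F$ has inseparable degree less than $N=p^n$.

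Let $X^0$ be the component of $X|_U$ over $L$ that contains the rational point $y_+$. It is geometrically connected. Let $J\le G$ be its stabilizer. By (7.1), $J$ is the stabilizer of a component of $Y$, and $X^0$ is connected over every subannulus of length at least $\delta$. Since $z(Y)\ne0$, the ramification indices at $t_1,\dots,t_n$ are divisible by $p$.

Proposition 5.1 now applies to $X^0|_{A[-1,1]}$, with $b_j=[s_j]$ and $\lambda_j=p^{j\eta}$. It gives $O_p(J)\ne1$. By Lemma 6.2, $\varepsilon(Y)=0$, a contradiction.

This proves (7.2) and Proposition 2.1, and with it Theorems A, B and C. ∎

## References

[Al] J. L. Alperin, *Weights for finite groups*, Proc. Sympos. Pure Math. 47 (1987), 369–379.

[Be] V. G. Berkovich, *Étale cohomology for non-Archimedean analytic spaces*, Publ. Math. IHÉS 78 (1993), 5–161.

[BGR] S. Bosch, U. Güntzer, R. Remmert, *Non-Archimedean Analysis*, Springer, 1984.

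[BN] O. Brunat, R. Nath, *The Navarro conjecture for the alternating groups*, Algebra Number Theory 15 (2021), 821–862.

[Ch] S. Chen, *A reduction theorem for the Alperin–McKay–Navarro conjecture*, arXiv:2609.33507.

[DHZ] Y. Du, X. Huang, J. Zhang, *The blockwise Navarro Alperin weight conjecture for double covers of symmetric and alternating groups*, arXiv:2509.13673.

[FFZ1] Z. Feng, Q. Fu, Y. Zhou, *A reduction theorem for the Navarro Alperin weight conjecture*, arXiv:2312.02594.

[FFZ2] Z. Feng, Q. Fu, Y. Zhou, *A reduction theorem for the blockwise Navarro Alperin weight conjecture via $\mathcal H$-triples*, arXiv:2512.15243.

[Ga] M. Garuti, *Prolongement de revêtements galoisiens en géométrie rigide*, Compositio Math. 104 (1996), 305–331.

[KM] R. Kessar, G. Malle, *Quasi-isolated blocks and Brauer's height zero conjecture*, Ann. of Math. 178 (2013), 321–384.

[KR] R. Knörr, G. R. Robinson, *Some remarks on a conjecture of Alperin*, J. London Math. Soc. 39 (1989), 48–60.

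[KX] K. S. Kedlaya, L. Xiao, *Differential modules on $p$-adic polyannuli*, J. Inst. Math. Jussieu 9 (2010), 155–201; arXiv:0804.1495.

[Lü] W. Lütkebohmert, *Riemann's existence problem for a $p$-adic field*, Invent. Math. 111 (1993), 309–330.

[N1] G. Navarro, *Characters and Blocks of Finite Groups*, Cambridge University Press, 1998.

[N2] G. Navarro, *The McKay conjecture and Galois automorphisms*, Ann. of Math. 160 (2004), 1129–1140.

[OA] OpenAI, *The blockwise Alperin weight conjecture*, preprint, 23 September 2026, github.com/openai/math.

[Po] B. Poonen, *Maximally complete fields*, Enseign. Math. 39 (1993), 87–106.

[Ra] L. Ramero, *Local monodromy in non-archimedean analytic geometry*, Publ. Math. IHÉS 102 (2005), 167–280.

[RW] M. Romagny, S. Wewers, *Hurwitz spaces*, Sémin. Congr. 13 (2006), 313–341.

[Sa] B. Sambale, *Blocks with defect group $D_{2^n}\times C_{2^m}$*, J. Pure Appl. Algebra 216 (2012), 119–125.

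[T1] A. Turull, *The strengthened Alperin–McKay conjecture for $p$-solvable groups*, J. Algebra 394 (2013), 79–91.

[T2] A. Turull, *The strengthened Alperin weight conjecture for $p$-solvable groups*, J. Algebra 398 (2014), 469–480.

[Xi] L. Xiao, *On refined ramification filtrations in the equal characteristic case*, arXiv:0911.1802.

[Zh] Q. Zhou, *The inductive Navarro–Alperin weight condition for the Suzuki and Ree groups*, arXiv:2611.01608.
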